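\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IQbar}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Gbar}{\overline{G}}
\newcommand{\hhat}{\widehat{h}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\pr}{\mathrm{pr}}

\begin{document}

\title[Optimal Height Cones]{Optimal Height Cones in the Bounded Height Theorem for Semiabelian Varieties}
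\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a subvariety of a semiabelian $\IQbar$-variety of dimension $g$. K\"uhne proved that the height is bounded on the non-anomalous points of $X$ lying in a sufficiently narrow height cone around the algebraic subgroups of codimension $\geq s$. We determine how wide this cone may be. If $X$ is cut out by sections of a polarization with top self-intersection number $V$, then the aperture can be taken to be $V^{-(g-s)}$ times a constant depending only on $g$. For all $1\le s<g$, this is best possible up to the constant. Our height bound on this cone is polynomial in the degree and linear in the height of the equations of $X$.
\end{abstract}

\maketitle

Let $G$ be a semiabelian variety of dimension $g$ over $\IQbar$ and let $X\subseteq G$ be a closed subvariety, not necessarily irreducible. Fix an integer $1\le s<g$ and put $m=g-s$. We write $G^{[s]}$ for the union of the algebraic subgroups of codimension $\ge s$. A point $x\in X$ is $s$-anomalous if some connected algebraic subgroup $H$ satisfies
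\begin{equation}\label{eq:anomalous}
\dim_x \bigl(X\cap (x+H)\bigr)>\max\{0,\dim H-m\}.
\end{equation}
These points form a Zariski closed subset $X^{(s)}$ of $X$ (\cite{Kirby}, see the introduction of \cite{Kuehne}). For a height $h_L$, the cone $C(G^{[s]},h_L,\varepsilon)$ of aperture $\varepsilon$ consists of the sums $a+b$ with $a\in G^{[s]}$ and $h_L(b)\le\varepsilon\max\{1,h_L(a)\}$. The following theorem contains the Bounded Height Conjecture of Bombieri, Masser, and Zannier \cite{BMZ}. It is due to Habegger for tori \cite{HabTori} and abelian varieties \cite{HabAb}, and to K\"uhne \cite{Kuehne} in general.

\begin{theorem}\label{thm:kuehne}
Let $h_L$ be a Weil height for an ample line bundle on a compactification of $G$. There is an $\varepsilon>0$ such that $h_L$ is bounded on $(X\setminus X^{(s)})\cap C(G^{[s]},h_L,\varepsilon)$.
\end{theorem}

The proofs combine Ax's theorem with a compactness argument, and they estimate neither $\varepsilon$ nor the height. The same holds for Ge's extension to abelian schemes \cite{Ge}. In tori, explicit results for curves and for subgroups of small dimension are given in \cite{HabSmall}. For an arbitrary irreducible $X\subseteq\Gm^g$, Habegger \cite{HabEff} bounded the height on $(X\setminus X^{(s)})\cap G^{[s]}$ by
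\begin{equation}\label{eq:habegger}
(2\deg X)^{\kappa}(1+h(X)),\qquad \kappa=\bigl(600g^7(2g)^{g^2}\bigr)^{\dim X}.
\end{equation}

Our main result gives the optimal aperture, together with a polynomial height bound, for every semiabelian variety. It refers to a \emph{free polarization} $L$, a line bundle built from a symmetric lattice polytope and the square of a symmetric ample line bundle on the abelian quotient. We write $\Gamma(L)$ for its space of sections and $\hhat_L$ for its canonical height (see Section \ref{sec:prelim}).

\begin{theorem}\label{thm:main}
Let $L$ be a free polarization of $G$ and fix a basis $z$ of $\Gamma(L)$. Let $X$ be the zero set in $G$ of some forms in $z$ of degree $\le\delta$ and height $\le h_X$, where $\delta\geq 1$ is an integer. Put $V=\delta^g(L^g)$. Then all $x\in X\setminus X^{(s)}$ and all $a\in G^{[s]}$ satisfy
\begin{equation}\label{eq:main}
\hhat_L(x)\le\max\bigl\{\,c\,V^{m}\,\hhat_L(x-a),\ \ \gamma\,V^{sm+1}(h_X+\delta V^m)\,\bigr\}.
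\end{equation}
Here $c\ge1$ depends only on $g$, and $\gamma\ge1$ only on $(G,L,z)$. If $G$ is the product of a torus and an abelian variety, the term $\delta V^m$ can be replaced by $\delta$.
\end{theorem}

A point $x=a+b$ of a cone of aperture $\varepsilon\le1/4$ satisfies $\hhat_L(b)\le\varepsilon(4\hhat_L(x)+2)$. Hence the second term of \eqref{eq:main} bounds the height on $(X\setminus X^{(s)})\cap C(G^{[s]},\hhat_L,\varepsilon)$ for
\[
\varepsilon=(8cV^{m})^{-1}.
\]
This aperture depends on $G$ and $X$ only through $g$ and $V$. Theorem \ref{thm:kuehne} follows by the comparison of heights in \cite[Section 7.1]{Kuehne}. For tori, taking the equations that come from the Chow form of $X$ replaces the exponent $\kappa$ in \eqref{eq:habegger} by one below $g^3$, at the cost of a factor depending on $g$.

In Section \ref{sec:optimal} we show by examples in tori that the factor $V^m$ in the first term of \eqref{eq:main} is optimal for all $g$ and $s$. We do not obtain an optimal second term. The same examples show that the coefficient of $h_X$ must grow at least like $V^m/\delta$, and we leave open whether this suffices. We also make no attempt to compute $\gamma$.

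The geometric core of the proof is an inequality for curves.

\begin{theorem}\label{thm:curves}
Let $X\subseteq G$ be the zero set of some sections of a free polarization $L$, and let $C\subseteq X$ be an irreducible curve not contained in $X^{(s)}$. Then every polarization $M\le L$ satisfies
\[
(M\cdot C)\ \ge\ c'\,\frac{(M^g)^{1/(m+1)}}{(L^g)}\,(L\cdot C),
\]
where $c'>0$ depends only on $g$.
\end{theorem}

The argument has three steps. In the first (Sections \ref{sec:equations} and \ref{subsec:minima}), we filter the conormal space of $C$ by the degrees of the equations of $C$ and prove an analogue of Minkowski's second theorem. If $(M\cdot C)$ is too small, a comparison of the filtrations for $L$ and $M$ shows that some conormal vectors of $X$ also come from equations having very small degree on $C$.

In the second step (Section \ref{subsec:subgroups}), we place the two systems of equations on the two factors of $G\times G$. The difference map then produces an algebraic subgroup that makes $C$ anomalous. This takes the place of both Ax's theorem and compactness.

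In the third step (Section \ref{sec:proof}), Theorem \ref{thm:curves} supplies the positivity needed to construct auxiliary forms on every subvariety of $X$ through $x$. A descent with the arithmetic B\'ezout theorem concludes the proof.

Several ingredients have known models. Working with line bundles on $G$ instead of its quotients is K\"uhne's idea, and the third step follows the pattern of \cite{HabEff}. Lemma \ref{lem:hilbert} is a version of the interpolation estimate of Chardin and Philippon \cite{CP}. Lemma \ref{lem:minkowski} is analogous to results of Walsh \cite{Walsh} in affine space and of Ambro and Ito \cite{AI} at a point. Fractional line bundles are handled through isogenies as in \cite{JP}, and the use of the theta group in Lemma \ref{lem:coordinates} goes back to Bost \cite{Bost}. Jacobian conditions are used to detect anomalous subvarieties in \cite{BMZ}.

\medskip
\textbf{Notations and conventions.} \textit{Varieties.} Varieties and points are defined over $\IQbar\subset\mathbb C$. Tangent spaces are identified with subspaces of $\Lie G$ by translation. The zero set of an ideal $\cI\subseteq\cO_G$ is $Z(\cI)$.

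\textit{Constants.} The constants $c_i$ and those implied by $\ll$ and $\asymp$ are positive and depend only on $g$.

\textit{Heights.} Sums over places carry the usual weights. The height $h$ of a projective point, or of the coefficient vector of a form, is taken with the euclidean norm at the infinite places.

\section{Preliminaries on Semiabelian Varieties}\label{sec:prelim}

\subsection{Compactifications}
Let $\Gm^t$ be the toric part of $G$ and $\pi:G\to A$ its abelian quotient. Then $\pi_*\cO_G=\bigoplus_{\chi\in\IZ^t}Q_\chi$, where $Q_\chi\in\Pic^0(A)$ is rigidified and additive in $\chi$.

A \emph{class} is a pair $M=(P,N)$ of a rational polytope $P=-P$ in $\IR^t$ and a symmetric nef $N\in\Pic(A)_\IQ$. Classes are added and scaled componentwise. We write $(P,N)\le(P',N')$ if $P\subseteq P'$ and $N'-N$ is nef. A class is a \emph{polarization} if $\dim P=t$ and $N$ is ample. A polarization is \emph{free} if $P$ has integral vertices and $N$ is the square of a symmetric line bundle; this square is then well defined in $\Pic(A)$.

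A smooth projective toric variety whose fan refines the normal fan of $P$ gives a smooth $G$-equivariant compactification $\Gbar\to A$ (see \cite[Section 2]{Kuehne}). The polytope $P$ defines an effective $\IQ$-divisor supported on the boundary. Adding the pullback of $N$, we regard $M$ as a $\IQ$-line bundle on $\Gbar$. If $M$ is free, toric vanishing in the fibers gives
\begin{equation}\label{eq:sections}
H^i(\Gbar,M)=\bigoplus_{\chi\in P\cap\IZ^t}H^i(A,N\otimes Q_\chi).
\end{equation}
This is zero for $i>0$ and is denoted by $\Gamma(M)$ for $i=0$. Each $N\otimes Q_\chi$ is globally generated, and hence so is $M$. Moreover, $M$ comes from an ample line bundle on the normal compactification $G_M$ given by the normal fan of $P$. By \eqref{eq:sections} and Castelnuovo--Mumford regularity \cite[Theorem 1.8.5]{Laz}, the bundle $kM$ is normally generated, and so very ample on $G_M$, for $k\ge g+1$.

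It follows that all classes are nef. Their intersection numbers $(M_1\cdots M_d\cdot Y)$ with the closure of a $d$-dimensional subvariety $Y\subseteq G$ do not depend on $\Gbar$, and they are monotone in each $M_i$. Counting dimensions in \eqref{eq:sections} gives
\begin{equation}\label{eq:volume}
(M^g)=g!\,\vol(P)\,(N^{\dim A})/(\dim A)!.
\end{equation}
We have $[n]^*M=(nP,n^2N)$. Pulling back all $M_i$ and $Y$ by $[n]$ multiplies an intersection number by $\deg[n]$.

Nefness also yields B\'ezout's inequality. Let $Y$ have pure dimension $e+1$, let $f_i\in\Gamma(M_i)$, and let $C$ be a union of one-dimensional components of $Y\cap\{f_1=\dots=f_e=0\}$. Then every class $M$ satisfies
\begin{equation}\label{eq:bezout}
(M\cdot C)\le(M\cdot M_1\cdots M_e\cdot Y).
\end{equation}

\subsection{Heights}
The bundles $N$ and $Q_\chi$ carry canonical adelic metrics \cite[Section 9.5]{BG}. The tautological trivialization of $\pi^*Q_\chi$ has $v$-adic norm $e^{-\langle\chi,\lambda_v\rangle}$ for a homomorphism $\lambda_v:G(\mathbb C_v)\to\IR^t$ (cf.\ \cite[Proposition 2.6]{Vojta}). The canonical height of a class $M$ is
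\[
\hhat_M(x)=\hhat_N(\pi(x))+\sum_v\max_{\chi\in P}\langle\chi,\lambda_v(x)\rangle .
\]
It is a Weil height for $M$. On $G$ it is non-negative, it is additive and monotone in $M$, and it satisfies $\hhat_M(x\pm y)\le2\hhat_M(x)+2\hhat_M(y)$. It comes from the metrics $\|\cdot\|_{\pi^*N,v}\exp(-\max_{\chi \in P}\langle\chi,\lambda_v\rangle)$ on $M|_G$. For free $M$, the inclusions $H^0(A,N\otimes Q_\chi)\subseteq\Gamma(M)$ do not increase these norms.

\subsection{Subgroups}
Let $L=(P,N)$ be a polarization and $H\subseteq G$ a connected algebraic subgroup. Let $U_H\subseteq\IR^t$ be spanned by the characters that are trivial on $H\cap\Gm^t$. Let $p_H\in\End(A)_\IQ$ be the projector with kernel $\Lie\pi(H)$ that is orthogonal for the hermitian form of $N$. We set
\[
L_H=(P\cap U_H,\ p_H^*N)\le L .
\]

\begin{lemma}\label{lem:subgroup}
The height $\hhat_{L_H}$ is invariant under translation by $H$ and by torsion points. For rational $R\ge1$, we have $((L+RL_H)^g)\asymp R^{\codim H}(L^g)$.
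\end{lemma}

\begin{proof}
If $\chi$ is trivial on $H\cap\Gm^t$, then $Q_\chi$ comes from $A/\pi(H)$ and $\langle\chi,\lambda_v\rangle$ comes from $G/H$. This gives the first assertion. For the second we use \eqref{eq:volume}. The abelian factor is multiplied by $(1+R)^{\codim\pi(H)}$. Up to constants, the volume of a symmetric convex body is the volume of its section by $U_H$ times that of its image in $\IR^t/U_H$. Passing from $P$ to $P+R(P\cap U_H)$ dilates the section by $1+R$ and preserves the image.
\end{proof}

\section{Equations of Bounded Degree}\label{sec:equations}

We write $\cJ(\cI^\alpha)$ for multiplier ideals and refer to \cite[Chapter 9]{Laz} for their properties.

\begin{lemma}\label{lem:nadel}
Let $M$ be free and let $0\ne\cI\subseteq\cO_G$ be generated by a subspace of $\Gamma(M)$.
\begin{enumerate}
\item[(a)] For rational $0<\alpha\le g$, the ideal $\cJ(\cI^\alpha)$ is generated by a subspace of $\Gamma((2g+1)M)$.
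\item[(b)] The isolated points of $Z(\cI)$ impose independent conditions on $\Gamma((g+1)M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\overline\cI$ be the base ideal of the subspace on $\Gbar$, and let $\rho:\Gbar\to G_M$ be the natural map. The canonical sheaf $\omega_{\Gbar}$ is the ideal of the boundary. Hence $\mathcal F=\rho_*(\omega_{\Gbar}\otimes\cJ(\overline\cI{}^{\alpha}))$ is an ideal sheaf extending $\cJ(\cI^\alpha)$. By Nadel's vanishing theorem \cite[Section 9.4]{Laz}, the sheaf $\omega_{\Gbar}\otimes\cJ(\overline\cI{}^{\alpha})(kM)$ has no higher cohomology for $k>g$. As this holds for all large $k$, the higher direct images under $\rho$ vanish. Thus $H^i(G_M,\mathcal F(kM))=0$ for $i>0$ and $k>g$.

Assertion (a) now follows from Castelnuovo--Mumford regularity. For $\alpha=g$, isolated points of $Z(\cI)$ are isolated zeros of $\mathcal F$. So the vanishing of $H^1$ gives (b).
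\end{proof}

Let $\cH_Y(M)$ be the dimension of the image of $\Gamma(M)$ under restriction to a subvariety $Y$.

\begin{lemma}\label{lem:hilbert}
Let $M$ be free and let $Y\subseteq G$ be reduced of pure dimension $d\ge1$. Then $\cH_Y(kM)\le(d+1)k^d(M^d\cdot Y)$ for $k\ge1$. If $Y$ is a union of components of the zero set of a subspace $W\subseteq\Gamma(lM)$, and if $k\ge(g+1)l$, then
\[
\cH_Y(kM)\ge\binom{k-(g+1)l+d}{d}(M^d\cdot Y).
\]
\end{lemma}

\begin{proof}
An irreducible $d$-dimensional variety spanning $\IP^r$ has degree at least $r+1-d$. Applied to the image of each component of $Y$, this gives the upper bound.

For the lower bound, choose general $\ell_0,\dots,\ell_d\in\Gamma(M)$. The set $\Sigma=Y\cap\{\ell_1=\dots=\ell_d=0\}$ consists of $(M^d\cdot Y)$ smooth points of $Y$, at which the $\ell_i/\ell_0$ are local coordinates. They are isolated common zeros of $W$ and $\ell_1^l,\dots,\ell_d^l$. By Lemma \ref{lem:nadel} (b), for each $y\in\Sigma$ there is an $f_y\in\Gamma((g+1)M)$ vanishing on $\Sigma\setminus\{y\}$ but not at $y$. Suppose that $\sum_y F_y(\ell_0,\dots,\ell_d)f_y$ vanishes on $Y$ for forms $F_y$ of equal degree, not all zero. Choose $y$ such that $F_y$ has least order at $(1:0:\dots:0)$. At $y$, its term has strictly smaller order than all other terms, which is absurd. The lower bound follows.
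\end{proof}

Now let $M$ be any polarization. An ideal $\cI\subseteq\cO_G$ is \emph{$M$-generated at level $n$} if $nM$ is free and $[n]^*\cI$ is generated by a subspace of $\Gamma([n]^*M)$. It is \emph{$M$-generated} if this holds for some $n$, and hence for all multiples of $n$. Sums of $M$-generated ideals are $M$-generated. Multiplying by sections without common zeros shows that an $M$-generated ideal is $\tau M'$-generated whenever $M\le M'$ and $\tau>1$ is rational.

\begin{lemma}\label{lem:envelope}
There is an integer $c_1\geq 2$ with the following property. Let $C\subseteq G$ be an irreducible curve with generic point $\xi$, and let $\cI$ be an $M$-generated ideal vanishing on $C$. Then there are an ideal $\cI'\supseteq\cI$, which is $c_1M$-generated at the same level, and an irreducible $Y\supseteq C$ such that
\begin{enumerate}
\item[(a)] $Y$ is smooth at $\xi$, and its ideal agrees with $\cI'$ at $\xi$;
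\item[(b)] for each $\IQbar$-subspace $U\subseteq\Lie G$, the dimension of $T_yY\cap U$ is the same at general points of $C$ as at general points of $Y$.
\end{enumerate}
\end{lemma}

We call such a $Y$ an \emph{envelope} of $C$ for $\cI$.

\begin{proof}
For an ideal $\cJ$, a subspace $U$, and $1\le r\le g$, let $\cJ_{U,r}$ be generated by $\cJ$ and the $r\times r$ determinants $\det(\partial_if_j)$ with $\partial_i\in U$ and $f_j\in\cJ$. If $\cJ$ is $M$-generated at level $n$, then $\cJ_{U,r}$ is $2gM$-generated at level $n$. Indeed, invariant vector fields extend to $\Gbar$, so $f'\partial f-f\partial f'\in\Gamma(2[n]^*M)$ for all $f,f'\in\Gamma([n]^*M)$, and the sections $f'$ have no common zero.

If $\cI=0$, take $Y=G$. Otherwise let $\alpha\le g$ be the log canonical threshold of $\cI$ at $\xi$. Near $\xi$, the ideal $\cJ(\cI^\alpha)$ is the reduced ideal of the union of the log canonical centers. This union contains $C$ and lies in $Z(\cI)$. Hence $\cJ=\cI+\cJ(\cI^\alpha)$ vanishes on $C$ and is radical at $\xi$. Multiplier ideals commute with \'etale pullback, so $\cJ$ is $(2g+1)M$-generated by Lemma \ref{lem:nadel} (a).

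Let $d$ be the largest dimension of a component of $Z(\cJ)$ containing $C$. If the differentials of $\cJ$ have rank $<g-d$ at $\xi$, replace $\cI$ by $\cJ_{\Lie G,\,g-d}$. If not, $\cJ$ defines near $\xi$ a smooth variety $Y$ of dimension $d$, and we are done unless (b) fails for some $U$. In that case, let $r$ be the rank of the differentials of $\cJ$, restricted to $U$, at the generic point of $Y$. Their rank at $\xi$ is smaller, and we replace $\cI$ by $\cJ_{U,r}$.

After either replacement the new ideal vanishes on $C$, and all components of its zero set containing $C$ have dimension $<d$. The process therefore ends after at most $g$ rounds.
\end{proof}

\section{Successive Minima and Algebraic Subgroups}\label{sec:curves}

In this section, $C\subseteq G$ is an irreducible curve with generic point $\xi$ and function field $K$.

\subsection{Successive minima}\label{subsec:minima}
For a polarization $M$, let $\cI(M)$ be the largest $M$-generated ideal vanishing on $C$. If $nM$ is free, then $[n]^*M$ is invariant under translation by $G[n]$. The ideal generated by all its sections vanishing on $[n]^{-1}C$ therefore descends to $G$. Hence
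\begin{equation}\label{eq:descent}
\text{every section of $[n]^*M$ vanishing on $[n]^{-1}C$ lies in $[n]^*\cI(M)$.}
\end{equation}
Let $S(M)\subseteq(\Lie G)^\vee\otimes K$ be the space of differentials at $\xi$ of elements of $\cI(M)$. As the rational number $\tau$ grows, $S(\tau M)$ increases and eventually fills the conormal space of $C$. We set
\[
\omega_i(M)=\inf\{\tau>0\mid\dim S(\tau M)\ge i\},\qquad1\le i\le g-1 .
\]

\begin{lemma}\label{lem:minkowski}
We have $\omega_1(M)\cdots\omega_{g-1}(M)\asymp(M\cdot C)/(M^g)$.
\end{lemma}

\begin{proof}
Write $\omega_i=\omega_i(M)$ and take rational numbers $\tau_i>\omega_i$. At a common level $n$, choose a general section $f_i$ in a subspace generating $[n]^*\cI(\tau_iM)$. The differentials of $f_1,\dots,f_{g-1}$ are independent at all generic points of $[n]^{-1}C$. So \eqref{eq:bezout} gives $(M\cdot C)\le\tau_1\cdots\tau_{g-1}(M^g)$. This proves the lower bound, and in particular $\omega_1>0$.

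For the upper bound, put $\omega_0=0$, $\omega_g=\infty$, and $c_2=4(g+1)c_1$. Call $i\in\{0,\dots,g-1\}$ a gap if $\omega_{i+1}>c_2\omega_i$. Let $i$ be a gap and $\omega_i<\tau<\omega_{i+1}/c_1$. The conormal space at $\xi$ of an envelope for $\cI(\tau M)$ lies between $S(\tau M)$ and $S(c_1\tau M)$, which both have dimension $i$. Thus $\cI(\tau M)$ itself defines near $\xi$ a smooth irreducible variety $Y_i$ of codimension $i$. Since the ideals increase with $\tau$, the variety $Y_i$ does not depend on $\tau$ in this range. We have $Y_0=G$ and $Y_{g-1}=C$.

Let $i<j$ be consecutive gaps and choose a rational $\tau$ with $\omega_{i+1}<c_2\tau<2\omega_{i+1}$. Both $\tau$ and $(g+1)\tau$ lie in the above range, and $\omega_{i+1},\dots,\omega_j\ll\tau$. Let $n$ be a level for $\cI(\tau M)$ and put $M'=[n]^*(\tau M)$. Then $[n]^{-1}Y_i$ is a union of components of the zero set of a subspace of $\Gamma(M')$. By \eqref{eq:descent}, a section of $(g+1)M'$ vanishing on $[n]^{-1}Y_j$ also vanishes on $[n]^{-1}Y_i$. Hence
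\[
\cH_{[n]^{-1}Y_i}((g+1)M')\le\cH_{[n]^{-1}Y_j}((g+1)M').
\]
Applying Lemma \ref{lem:hilbert} to both sides and dividing by $\deg[n]$, we obtain
\[
\omega_{i+1}\cdots\omega_j\,(M^{g-i}\cdot Y_i)\ll\tau^{j-i}(M^{g-i}\cdot Y_i)\ll(M^{g-j}\cdot Y_j).
\]
The product over all pairs of consecutive gaps is the upper bound.
\end{proof}

\subsection{Constructing a subgroup}\label{subsec:subgroups}

\begin{proposition}\label{prop:rigidity}
There is a constant $c_3$ with the following property. Let $L,L'$ be polarizations with $(L\cdot C)>c_3(L^g)(L'\cdot C)$. Then there is a connected algebraic subgroup $H$ such that
\begin{enumerate}
\item[(a)] $S(L)\cap S(L')$ annihilates $\Lie H$;
\item[(b)] $\dim_x\bigl(Z(\cI(L))\cap(x+H)\bigr)\ge1$ for every $x\in C$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $G\times G$, consider the polarization $M=\pr_1^*L+\pr_2^*L'$, the diagonal copy $C'$ of $C$, and the homomorphism $\sigma(y,y')=y-y'$. The ideal $\pr_1^*\cI(L)+\pr_2^*\cI(L')$ is $M$-generated and vanishes on $C'$. Lemma \ref{lem:envelope}, applied in dimension $2g$, gives an envelope
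\[
C'\subseteq Y\subseteq Z(\cI(L))\times Z(\cI(L')).
\]
Near the generic point of $C'$, it is defined by a $c_4M$-generated ideal.

We claim that the closure of $\sigma(Y)$ is a subgroup. By Lemma \ref{lem:envelope} (b) with $U=\ker d\sigma$, the map $\sigma|_Y$ has constant rank near a general point $y_0$ of $C'$. It therefore maps a small euclidean neighborhood of $y_0$ submersively onto a complex submanifold through $0$. The tangent space of this submanifold at $0$ is $W=d\sigma(T_{y_0}Y)$, which is defined over $\IQbar$. Since $\sigma(C')=\{0\}$, we have $d\sigma(T_yY)=W$ for all $y\in C'$ near $y_0$, and hence for general $y\in C'$.

Now Lemma \ref{lem:envelope} (b) with $U=d\sigma^{-1}(W)$ shows that $d\sigma(T_yY)=W$ for general $y\in Y$. So the closure $H$ of $\sigma(Y)$ has tangent space $W$ at its general points. It is then stable under the flows of $W$, and its stabilizer has dimension $\dim H$. As $0\in H$, it is a connected algebraic subgroup with $\Lie H=W$.

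A covector in $S(L)\cap S(L')$ annihilates both projections of the tangent space of $Y$ at the generic point of $C'$. It therefore annihilates $W$, which proves (a).

If $C'$ were a component of $Y\cap(G\times C)$, then \eqref{eq:bezout}, applied at a suitable level to $g$ general equations, would give
\[
(L\cdot C)=(\pr_1^*L\cdot C')\le c_4^g\,\bigl(\pr_1^*L\cdot M^g\cdot(G\times C)\bigr)=g\,c_4^g\,(L^g)(L'\cdot C).
\]
This is excluded for $c_3=gc_4^g$. Hence $C'$ lies in an irreducible subvariety of $Y\cap(G\times C)$ of dimension $\ge2$. Its fiber over any $x\in C$ has positive dimension at $(x,x)$. The first projection embeds this fiber into $Z(\cI(L))\cap(x+H)$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}]
Let $Y\subseteq X$ be an envelope of $C$ for the given equations of $X$, and put $L_1=c_1L$. The conormal space $S_Y$ of $Y$ at $\xi$ lies in $S(L_1)$, and $Z(\cI(L_1))\subseteq X$. Choose a rational number
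\[
\tau_0\asymp\frac{(L\cdot C)}{(L^g)(M\cdot C)}
\]
such that Proposition \ref{prop:rigidity} applies to $L_1$ and $\tau_0M$. Let $H$ be the resulting subgroup.

Let $r$ be the dimension of the image of $S_Y$ in $(\Lie H)^\vee\otimes K$. By Lemma \ref{lem:envelope} (b), the general fiber of $Y\to G/H$ over its image has dimension $\dim H-r$. Semicontinuity and Proposition \ref{prop:rigidity} (b) give
\[
\dim_x\bigl(X\cap(x+H)\bigr)\ge\max\{1,\dim H-r\}\qquad\text{for all }x\in C .
\]
Since $C\not\subseteq X^{(s)}$, a comparison with \eqref{eq:anomalous} shows that $r\ge m$. By Proposition \ref{prop:rigidity} (a), the space $S_Y\cap S(\tau_0M)$ has codimension at least $m$ in $S_Y$.

As $M\le L_1$, we have $S(\tau M)\subseteq S(2\tau L_1)$ for all $\tau$. For $1\le\tau\le\tau_0$, the larger space also contains $S_Y$, so the dimensions differ by at least $m$. We integrate this difference of step functions against $d\tau/\tau$ over $(0,\infty)$ and use Lemma \ref{lem:minkowski}:
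\[
\max\{1,\tau_0\}^m\le\prod_{i=1}^{g-1}\frac{2\,\omega_i(M)}{\omega_i(L_1)}\ll\frac{(M\cdot C)(L^g)}{(M^g)(L\cdot C)}\ll\frac1{\tau_0\,(M^g)} .
\]
Thus $\tau_0^{m+1}(M^g)\ll1$, which is the assertion.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We use the notation of Theorem \ref{thm:main} and write $L=(P,N)$. The letter $\gamma$ denotes constants that depend only on $(G,L,z)$ and may change from line to line.

\subsection{Reductions}
Up to torsion, $a$ lies in a connected subgroup $H$ of dimension $m-j$ for some $j\ge0$. Put $R=\lceil c_5V^{m/(j+1)}\rceil$, where $c_5\ge1$ is chosen below. Then
\begin{equation}\label{eq:R}
R\ll V^m\qquad\text{and}\qquad R^{\codim H}=R^{s+j}\ll V^{sm}.
\end{equation}
We may assume that $\hhat_L(x)>R\,\hhat_L(x-a)$, since otherwise \eqref{eq:main} holds. By Lemma \ref{lem:subgroup},
\begin{equation}\label{eq:near}
R\,\hhat_{L_H}(x)=R\,\hhat_{L_H}(x-a)\le\hhat_L(x).
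\end{equation}

\begin{lemma}\label{lem:approx}
There is an integer $e\geq 1$, depending only on $(G,L)$, for which one can find a symmetric lattice polytope $P'$ and $\psi\in\End(A)$ such that the free polarization $M_0=(P',\psi^*N)+2eL$ satisfies
\[
\tfrac e2(L+RL_H)\le M_0\le4e(L+RL_H).
\]
\end{lemma}

\begin{proof}
Give $\End(A)_\IR$ the operator norm for the hermitian form of $N$. Choose $e$ such that $[-1,1]^t\subseteq eP$ and the lattice $\End(A)$ has covering radius $\le\sqrt e$. Obtain $P'$ by symmetrically rounding the vertices of $eR(P\cap U_H)$. Each of these two polytopes lies in the sum of the other and $eP$. Choose $\psi$ within $\sqrt e$ of $\sqrt{eR}\,p_H$. Then $\psi^*N\le2eR\,p_H^*N+2eN$ and $eR\,p_H^*N\le2\psi^*N+2eN$. The assertion follows.
\end{proof}

We set $M=(g+1)\delta M_0$ and $E=(g+1)e\delta L$. The bundle $M$ is normally generated. From \eqref{eq:R}, \eqref{eq:near}, and Lemma \ref{lem:subgroup} we obtain
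\begin{equation}\label{eq:upper}
\hhat_M(x)\le8\,\hhat_E(x)\qquad\text{and}\qquad\Delta:=(M^g)\le\gamma V^{sm+1}.
\end{equation}

On the other hand, apply Theorem \ref{thm:curves} to $\delta(L+RL_H)/2R\le\delta L$. By Lemma \ref{lem:subgroup}, the smaller polarization has top self-intersection $\asymp R^{j-m}V$. So every irreducible curve $C\subseteq X$ not contained in $X^{(s)}$ satisfies
\[
(M\cdot C)\gg(R^{j+1}V^{-m})^{1/(m+1)}(E\cdot C)\ge c_5^{1/(m+1)}(E\cdot C).
\]
Let $Y\subseteq X$ be irreducible of dimension $d\ge1$ with $x\in Y$. Then $Y\cap X^{(s)}$ is a proper closed subset of $Y$. Hence $d-1$ general sections of free polarizations cut out on $Y$ a curve without components in $X^{(s)}$. In $((M+9E)^d\cdot Y)$, we can therefore replace the factors by $M$ one at a time. For sufficiently large $c_5$, this gives
\begin{equation}\label{eq:positive}
((M+9E)^d\cdot Y)\le\bigl(1+\tfrac1{4g}\bigr)(M^d\cdot Y).
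\end{equation}

\subsection{A projective embedding}
Put $\mu_0=h_X+\delta R$ in general, and $\mu_0=h_X+\delta$ if $G=\Gm^t\times A$.

\begin{lemma}\label{lem:coordinates}
There is a family $w=(w_0,\dots,w_\nu)$ spanning $\Gamma(M)$, with $\log(\nu+1)\le\gamma\delta$, such that $X$ is the zero set in $G$ of linear forms in $w$ of height $\le h_X$, and such that
\[
\delta\,\hhat_L(y)-\gamma\mu_0\le h(w(y))\le\hhat_M(y)+\gamma\mu_0\qquad\text{for all }y\in G.
\]
\end{lemma}

\begin{proof}
Call a section $\beta$-small if its canonical norm is everywhere $\le1$ at the finite places and $\le e^\beta$ at the infinite places. For a non-zero section $f$ on $A$, put $\beta(f)=\sum_v\log\sup\|f\|_v$. Some non-zero algebraic multiple of $f$ is $(\beta(f)+1)$-small. To find the scalar, apply Minkowski's theorem to a high power of the required adelic bounds and extract a root.

Write $M=(P_1,N_1)$, so that $N_1=k_1N+k_2\psi^*N$ with $\delta\le k_1,k_2\le\gamma\delta$. Fix a basis $(\theta_i)$ of $H^0(A,N)$ with $\theta_0(0)\ne0$. After multiplication by a common integer, the $\theta_i$ and the members of $z$ are $\gamma$-small. We first include in $w$ all products
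\[
z^\alpha\,\theta_i^{k_1-\delta}\,\psi^*\theta_{i'}^{k_2},\qquad|\alpha|=\delta .
\]
They are $\gamma\delta$-small, and the factors following $z^\alpha$ have no common zero. This yields the linear equations of $X$ and the lower bound for $h(w(y))$.

We have $\log\dim\Gamma(M)\le\gamma\delta$. By \eqref{eq:sections}, it remains to show that $H^0(A,N_1\otimes Q_\chi)$ has a $\gamma\mu_0$-small basis for each $\chi\in P_1\cap\IZ^t$. Consider the non-zero section $\theta=\theta_0^{k_1}\psi^*\theta_0^{k_2}$ of $N_1$. Let $b\in A$ run through the points with $t_b^*N_1\cong N_1\otimes Q_\chi$. The translates $t_b^*\theta$ span $H^0(A,N_1\otimes Q_\chi)$, because the theta group acts irreducibly \cite[\S1, Theorem 2]{Mumford}. At each place, the translated metric is a constant multiple of the canonical one. The identity
\[
\hhat_{N_1}(y+b)=\hhat_{N_1}(y)+\hhat_{Q_\chi}(y)+\hhat_{N_1}(b)
\]
thus shows that $\beta(t_b^*\theta)=\beta(\theta)+\hhat_{N_1}(b)$. Taking $y=b$ also gives $2\hhat_{N_1}(b)=\hhat_{Q_\chi}(b)$, which is zero if $G=\Gm^t\times A$.

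In general, $\hhat_{Q_\chi}(b)$ is bilinear in $(\chi,b)$ and bounded by $\gamma|\chi|\hhat_N(b)^{1/2}$. For $\chi\in U_H$, it depends only on $p_H(b)$. By Lemma \ref{lem:approx}, each $\chi\in P_1$ is the sum of a vector of length $\le\gamma\delta$ and a vector in $U_H$ of length $\le\gamma\delta R$. Since $N_1\ge\delta(N+R\,p_H^*N)$, we get
\[
2\hhat_{N_1}(b)\le\gamma\delta\,\hhat_N(b)^{1/2}+\gamma\delta R\,\hhat_N(p_H(b))^{1/2}\le\gamma\bigl(\delta R\,\hhat_{N_1}(b)\bigr)^{1/2}.
\]
Hence $\hhat_{N_1}(b)\le\gamma\delta R$, as required.
\end{proof}

\subsection{Height bounds}
We embed $G_M$ into $\IP^\nu$ by $w$, and from now on all forms are forms in $w$. For an irreducible $Y\subseteq\IP^\nu$, let $h(Y)\ge0$ be its projective height in the sense of \cite{Philippon}. For a point, this is the height $h$ used so far. We need four standard results.

\begin{enumerate}
\item[(i)] The essential minimum of $h$ on $Y$ lies between $h(Y)/((\dim Y+1)\deg Y)$ and $h(Y)/\deg Y$ \cite[Theorem 5.2]{Zhang}.
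\item[(ii)] If a form $F$ of degree $k$ does not vanish on $Y$, the components of $Y\cap\{F=0\}$ have total degree $\le k\deg Y$ and total height $\le k\,h(Y)+h(F)\deg Y$ \cite{Philippon}.
\item[(iii)] The forms of degree $k$ restrict to a space of dimension $\le\binom{k+\dim Y}{\dim Y}\deg Y$ on $Y$ \cite{Chardin}.
\item[(iv)] If $r$ linear forms of height $\le\eta$ define a $\IQbar$-vector space of dimension $q\ge1$, then this space contains a non-zero vector of height $\le r\eta/q+\frac12\log q+1$ \cite[Lemme 4.7]{DP}.
\end{enumerate}

Torsion points are dense in $G$, so (i) and Lemma \ref{lem:coordinates} give $h(G_M)\le\gamma\mu_0\Delta$.

\begin{lemma}\label{lem:auxiliary}
For each integer $l\ge1$ there are an integer $k=k(l,g)\ge l$ and a constant $\gamma_l\ge1$, depending only on $l$ and $(G,L,z)$, with the following property. Let $Y\ni x$ be an irreducible component of the zero set in $G_M$ of some forms of degree $\le l$, and put $\mu=\mu_0+h(Y)/\deg Y$. Then either $\hhat_E(x)\le\gamma_l\mu$, or some form of degree $\le k$ and height $\le\gamma_l\mu$ vanishes at $x$ but not on $Y$.
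\end{lemma}

\begin{proof}
If $Y=\{x\}$, the first alternative holds by Lemma \ref{lem:coordinates}. If $Y\cap G\not\subseteq X$, a linear equation of $X$ gives the second. So assume that $Y\cap G\subseteq X$ and $d=\dim Y\ge1$.

Taking powers of $g+1$ fixed sections of $L$ without common zeros, we obtain $\zeta_0,\dots,\zeta_g\in\Gamma(9E)$ with $|h(\zeta(y))-9\hhat_E(y)|\le\gamma\delta$ on $G$. We may assume that $\zeta_0(x)\ne0$. Let $\mathcal B$ be a set of monomials that is a basis for the forms of degree $k$ modulo those vanishing on $Y$. We look for forms $F_0,\dots,F_g$ in the span of $\mathcal B$ such that
\begin{equation}\label{eq:system}
F_i\,\zeta_0^k=F_0\,\zeta_i^k\quad\text{on }Y\cap G,\qquad1\le i\le g .
\end{equation}

Both sides of \eqref{eq:system} have degree $k$ in the products of a member of $w$ and a member of $\zeta$. These products embed $Y\cap G$ as a variety of degree at most $((M+9E)^d\cdot Y)$. By (iii) and \eqref{eq:positive}, the linear system \eqref{eq:system} has rank at most $(g+\frac14)\binom{k+d}d\deg Y$. As $M$ is normally generated, $\#\mathcal B=\cH_Y(kM)$. By Lemma \ref{lem:hilbert}, we can thus choose $k=k(l,g)$ such that the rank is at most $(g+\frac12)\#\mathcal B$. There are $(g+1)\#\mathcal B$ unknowns, so the space of solutions has dimension at least $\frac12\#\mathcal B$.

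By (i), the points $y\in Y\cap G$ with $h(w(y))\le\mu$ are dense in $Y$. The space of solutions is therefore defined by at most $(g+1)\#\mathcal B$ linear forms obtained by evaluating \eqref{eq:system} at such points. Each has height at most $k\,h(w(y))+k\,h(\zeta(y))\le\gamma k\mu$, by Lemma \ref{lem:coordinates}. Moreover $\log\#\mathcal B\le\gamma k\delta$. Hence (iv) gives a non-zero solution $F=(F_0,\dots,F_g)$ with $h(F)\le\gamma k\mu$.

The form $F_0$ does not vanish on $Y$, for otherwise all $F_i$ would be zero. If $F_0(x)=0$, the second alternative holds. If not, $(F_i(x))_i$ and $(\zeta_i(x)^k)_i$ are the same projective point. Lemma \ref{lem:coordinates} and \eqref{eq:upper} then give
\[
9k\,\hhat_E(x)-\gamma k\delta\le h(F)+k\,h(w(x))\le8k\,\hhat_E(x)+\gamma k\mu ,
\]
which is the first alternative.
\end{proof}

The forms provided by Lemma \ref{lem:auxiliary} can have large height when $\deg Y$ is small. To limit their effect on the other components, we raise the admissible height gradually.

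\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $J=g+g^2(sm+1)$, $l_0=1$, $l_{i+1}=k(l_i,g)$, and $\gamma^*=\max_{i<J}\gamma_{l_i}$. Let $\Theta\ge2\gamma^*$ be a parameter, set $\mu_i=\Theta^i\mu_0$, and suppose that
\begin{equation}\label{eq:large}
\hhat_E(x)>\mu_J .
\end{equation}
Let $Z_0=G_M$. For $1\le i\le J$, let $Z_i\subseteq Z_{i-1}$ be the zero set in $G_M$ of all forms of degree $\le l_i$ and height $\le\mu_i$ that vanish at $x$. Define
\[
\Phi_i=\sum_Y\Theta^{\dim Y}\bigl(h(Y)+\mu_i\deg Y\bigr),
\]
where $Y$ runs through the components of $Z_i$ containing $x$. We claim that $\Phi_{i+1}\le\gamma\Phi_i$, with $\gamma$ independent of $\Theta$. Each component counted by $\Phi_{i+1}$ is a component of $Y\cap Z_{i+1}$ for some $Y$ counted by $\Phi_i$. We distinguish two cases.

Assume first that $Y\subseteq Z_{i+1}$. In view of \eqref{eq:large}, both alternatives of Lemma \ref{lem:auxiliary} imply that $\gamma^*(\mu_0+h(Y)/\deg Y)>\mu_{i+1}$. Since $\gamma^*\mu_0\le\mu_{i+1}/2$, we get $\mu_{i+1}\deg Y\le2\gamma^*h(Y)$. So the contribution of $Y$ grows by a factor of at most $1+2\gamma^*$.

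Assume now that $Y\not\subseteq Z_{i+1}$. All components of $Y\cap Z_{i+1}$ have dimension $<\dim Y$. They are reached in at most $g$ rounds, in which every variety not yet contained in $Z_{i+1}$ is cut by an equation of $Z_{i+1}$ not vanishing on it. By (ii), each round multiplies the total of $h+\mu_{i+1}\deg$ by at most $l_{i+1}+1$. These components therefore contribute at most
\[
\Theta^{\dim Y-1}(l_{i+1}+1)^g\bigl(h(Y)+\mu_{i+1}\deg Y\bigr)\le(l_{i+1}+1)^g\,\Theta^{\dim Y}\bigl(h(Y)+\mu_i\deg Y\bigr).
\]
This proves the claim.

Since $x\in Z_J$, it follows that
\[
\Theta^J\mu_0\le\Phi_J\le\gamma\Phi_0\le\gamma\,\Theta^g\mu_0\Delta .
\]
This is false for $\Theta=\gamma\Delta^{1/(J-g)}$ with a sufficiently large $\gamma$. For this choice of $\Theta$, the assumption \eqref{eq:large} must fail. By \eqref{eq:upper} and the choice of $J$, we have $\Delta^{g/(J-g)}\le\gamma\delta$. Therefore
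\[
\delta\,\hhat_L(x)\le\hhat_E(x)\le\Theta^J\mu_0\le\gamma\,\delta\,\Delta\,\mu_0\le\gamma\,\delta\,V^{sm+1}\mu_0 .
\]
Together with \eqref{eq:R}, this proves the theorem.
\end{proof}

\section{Optimality of the Aperture}\label{sec:optimal}

This section is not needed for the proof of Theorem \ref{thm:main}. We take $G=\Gm^g$, written multiplicatively, and let $L$ be given by the cube $[-1,1]^g$. Then $\hhat_L$ is twice the sum of the usual Weil heights of the coordinates.

\begin{theorem}\label{thm:optimal}
Let $1\le s<g$ and let $\delta$ be a sufficiently large integer. There is a subvariety $X\subseteq\Gm^g$, defined by forms of degree $\ll\delta$, with the following property. There are pairs of points $x\in X\setminus X^{(s)}$ and $a\in G^{[s]}$, with $\hhat_L(x)$ arbitrarily large and $\dim_xX=s$, such that
\[
\hhat_L(x)\ge s^{-1}\delta^{gm}\,\hhat_L(xa^{-1}).
\]
\end{theorem}

Here $V\asymp\delta^g$, so the height is unbounded on the non-anomalous points in a cone of aperture $\asymp V^{-m}$. Furthermore, $a$ is a non-anomalous point of the translate $ax^{-1}X$, whose equations have height $\ll\delta\,\hhat_L(xa^{-1})+O_X(1)$. This gives the lower bound for the coefficient of $h_X$ mentioned in the introduction.

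\begin{proof}
Use coordinates $u_1,\dots,u_s,y_1,\dots,y_m$ on $G$. Let $G_0$ be the subtorus defined by $u_{i+1}=u_i^\delta$ for $1\le i<s$. It has the coordinates $u=u_1$ and $y_1,\dots,y_m$. Put $B=\delta^{g-1}$ and let $C\subset G_0$ be the curve
\[
y_i=q_i(u):=(u-i+1)^B(u-i),\qquad1\le i\le m .
\]
The characters $\chi_0=u$ and $\chi_i=y_i\chi_{i-1}^{-B}$ form a basis of the character group of $G_0$, and $\chi_i|_C=u-i$.

\textit{Equations for $C$.} Let $M$ be the polarization $[-\delta^s,\delta^s]\times[-\delta,\delta]^m$ of $G_0$. We claim that sections of $c_6M$ generate the ideal of $C$ at its generic point.

Consider the polynomials of degree $\le4m\delta^s$ in $u$ and $\le\delta$ in each $y_i$. They form a space of dimension $>4m\delta^g+4m\delta^s$, and their restrictions to $C$ have degree $\le2m\delta^g+4m\delta^s$ in $u$. So one of them is non-zero and vanishes on $C$. The derivation
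\[
\mathcal D=u(u-1)\cdots(u-m)\Bigl(\frac\partial{\partial u}+\sum_{i=1}^m\frac{q_i'(u)}{q_i(u)}\,y_i\frac\partial{\partial y_i}\Bigr)
\]
is tangent to $C$ and maps $\Gamma(kM)$ to $\Gamma((k+m)M)$. Starting from our polynomial, we pass to an envelope at level $1$. If $\mathcal D$ is not tangent to it, we add the $\mathcal D$-derivatives of its equations and repeat. The dimension drops each time. We arrive at an irreducible $Y$, with $C\subseteq Y\subsetneq G_0$, that is tangent to $\mathcal D$ and defined near the generic point of $C$ by sections of $c_6M$.

In the coordinates $u$ and $y_i/q_i(u)$, the derivation $\mathcal D$ is a multiple of $\partial/\partial u$. In these coordinates, $Y$ is therefore generically the product of the $u$-line and an irreducible $Z\subsetneq\Gm^m$. Let $d=\dim Z$. Choose $d+1$ of the coordinates such that $Z$ projects to a hypersurface, with irreducible equation $\sum_\alpha b_\alpha y^\alpha=0$. The corresponding projection of $Y$ has the equation
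\[
\sum_\alpha b_\alpha\,q(u)^{-\alpha}y^\alpha=0 .
\]
After clearing denominators and common factors, this equation is irreducible. Its degree in $u$ is at least $B$, because a non-trivial monomial in the $q_i$ has a zero or pole of order $\ge B$ at $u=i-1$, where $i$ is the least index occurring in it. Hence $Y$ has at least $B$ points over a general value of the $d+1$ chosen coordinates $y_i$. These points are isolated solutions of our equations in $u$ and the remaining $m-d-1$ variables. The multihomogeneous B\'ezout theorem gives $B\ll\delta^{s}\delta^{m-d-1}=B\delta^{-d}$. For large $\delta$, this forces $d=0$ and $Y=C$, which proves the claim.

Expanding the exponents of $u$ in base $\delta$, we lift these equations to $G$ and add the binomials defining $G_0$. We obtain equations $f_1,\dots,f_r$ of degree $\ll\delta$ whose differentials span the conormal space of $C$ in $G$ at its general points.

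\textit{Choice of $X$.} Fix such a point $x_0$ whose parameter $u_0$ has degree $>m$ over $\IQ$. The numbers $1/(u_0-i)$, $0\le i\le m$, are linearly independent over $\IQ$. So a subtorus whose Lie algebra contains $T_{x_0}C$ contains $G_0$ and has dimension $>m$. Consequently, for every subtorus $H$, the differentials at $x_0$ of $m$ general linear combinations $\sum_j\lambda_{ij}f_j$ have rank $\min\{m,\dim H\}$ on $\Lie H$.

The exceptional $(\lambda_{ij})$ lie on a hypersurface of degree $\le m$, defined over a number field that does not depend on $H$. Choosing the $\lambda_{ij}\in\IQbar$ successively of large degree, we avoid all these hypersurfaces. Let $X\supseteq C$ be the zero set of the resulting $m$ equations. Then $X$ is smooth of dimension $s$ at $x_0$, and $x_0\notin X^{(s)}$ by \eqref{eq:anomalous}. The same is then true at all but finitely many points of $C$.

\textit{The points.} Let $x\in C$ have a large integer $n$ as its parameter. Then $\hhat_L(x)\ge2B\log n$. Let $b\in G_0$ have all coordinates $y_i$ equal to $1$, and let its coordinate $u$ be a solution of $u^{(-B)^m}=n-m$. Then $\chi_m(b)=n-m=\chi_m(x)$. Hence $a=xb^{-1}$ lies in the kernel of $\chi_m$ on $G_0$, which has codimension $s$ in $G$. Finally,
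\[
\hhat_L(b)\le2s\,\delta^{s-1}B^{-m}\log n\le s\,\delta^{s-1}B^{-m-1}\,\hhat_L(x)=s\,\delta^{-gm}\,\hhat_L(x).\qedhere
\]
\end{proof}

\end{document}
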